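\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent{\it #1.}}{\hfill$\diamondsuit$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{On smooth actions of lattices of $SL(n,\R)$\\ in dimension $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf R\'esum\'e.} Nous classifions les actions $C^\infty$
pr\'eservant un volume des r\'eseaux de $SL(n,\R)$, $n\ge3$, sur les
vari\'et\'es ferm\'ees de dimension $n$.}

\medskip
\noindent{\small{\bf Abstract.} We classify the $C^\infty$ volume-preserving
actions of lattices of $SL(n,\R)$, $n\ge3$, on closed $n$-manifolds. Those with
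infinite image are obtained from affine tori by Katok--Lewis blow-ups. On $T^n$
they are smoothly conjugate to affine actions. The main tool is a $C^\infty$
linearization theorem, which needs no invariant volume.}

\bigskip
\noindent{\bf Abridged version}

\medskip
Zeghib \cite{Ze} studied actions of finite index subgroups of $SL(n,\Z)$ by
linearizing them at a fixed point and spreading the linearization over an
invariant open set, the Siegel domain. This method needs a linearization
theorem, which Cairns and Ghys \cite{CG} provide for analytic actions, and it
needs a fixed point. We prove the linearization theorem for $C^\infty$ actions.
We then show that an invariant volume always supplies a finite orbit, or an
invariant hypersurface that can serve in its place. The Siegel domains are
punctured tori, a volume estimate identifies their boundaries, and finitely many
of them fill the manifold.

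Throughout, $n\ge3$, $\Gamma$ is a lattice of $G=SL(n,\R)$, and $\alpha$ is a
$C^\infty$ action of $\Gamma$ on a connected $n$-manifold $M$. A property holds
\emph{virtually} if it holds for a subgroup of finite index, possibly after an
automorphism of $G$. We call $\Gamma$ \emph{integral} if it is virtually
contained in $SL(n,\Z)$.

A \emph{torus piece} is an open subset of $M$ on which $\alpha$ is virtually
smoothly conjugate to the linear action on $T^n\setminus F$ or on
$(T^n\setminus F)/\pm1$. Here $F$ is a finite set of \emph{punctures}, which in
the second case includes the fixed points of $-1$. A \emph{wall} is an embedded
$S^{n-1}$ or $\R P^{n-1}$ on which $\alpha$ is virtually smoothly conjugate to
the projective action. The blow-up of Katok and Lewis \cite{KL} is modelled on
the volume-preserving action
\[
L_\gamma(\theta,t)=\bigl(\gamma\theta/|\gamma\theta|,\ |\gamma\theta|^n\,t\bigr)
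\quad\text{on } S^{n-1}\times\R .
\]
On each side of $t=0$, it is linear in the coordinate $x=|t|^{1/n}\theta$.

\begin{theorem}\label{class}
Suppose that $M$ is closed, and that $\alpha$ preserves a smooth positive
density and has infinite image. Then $\Gamma$ is integral, and there is a finite
invariant family of disjoint walls, possibly empty, with the following
properties.

i) The complement of the walls is a finite disjoint union of torus pieces, and
$\Gamma$ preserves their flat affine structure.

ii) Near each wall, $\alpha$ is virtually smoothly conjugate to $L$ near $t=0$,
or to its quotient by $(\theta,t)\mapsto(-\theta,\pm t)$.

iii) The punctures correspond bijectively to the sides of the walls. On each
side, $x=|t|^{1/n}\theta$ is an affine coordinate centred at the puncture.
\end{theorem}

\begin{theorem}\label{torus}
i) Every $C^\infty$ volume-preserving action of $\Gamma$ on $T^n$ with infinite
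image is $C^\infty$-conjugate to an affine action.

ii) If $\Gamma\subset SL(n,\Z)$, the smooth conjugacy class of the linear action
is open and closed for the $C^0$ topology, among $C^\infty$ actions that
preserve some volume.
\end{theorem}

The next two statements do not assume an invariant volume.

\begin{theorem}\label{lin}
Near any fixed point, $\alpha$ is $C^\infty$-conjugate to its derivative.
\end{theorem}

\begin{theorem}\label{entropy}
Suppose that $M$ is closed. Let $\nu$ be an ergodic invariant probability for
which some element of $\Gamma$ has positive entropy. Then $\nu$ is carried by
finitely many torus pieces, and is a multiple of Haar measure on each.
\end{theorem}

The closest earlier result is the classification of \emph{analytic} actions by
Rodriguez Hertz and Wang \cite{RW}, which assumes no volume and rests on a
superrigidity theorem for analytic germs. It settles the analytic case of a
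conjecture of Fisher and Melnick \cite[Conjecture 3.6]{FMe}.
Theorem~\ref{class} settles the volume-preserving case in class $C^\infty$, and
Theorem~\ref{torus} answers Question 1.6 of \cite{BRW3}. Theorem~\ref{entropy}
turns the measurable conjugacy of Brown and Lee \cite{BL} into a smooth one. We
do not obtain the $C^\infty$ classification without an invariant volume.

\medskip\noindent\hrulefill\medskip

We write $V=\R^n$ and $B_r^*=\{x\in V:0<|x|<r\}$. The following known facts are
used throughout.

\smallskip
(R) A representation $\Gamma\to GL(n,\R)$ has finite image or is virtually the
standard one. The first cohomology of $\Gamma$ vanishes in every
finite-dimensional representation, and $\Gamma$ has property (T) \cite{Ma}.

(W) The word length of $\gamma\in\Gamma$ is $O(1+\log\|\gamma\|)$ \cite{LMR}. By
reduction theory, the cosets $g\Gamma$ with no element of norm at most $T$ have
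Haar measure $O(T^{-c})$, for some $c>0$.

(O) If $\Gamma$ is not integral, all its orbits in $V\setminus0$ are dense. This
follows from Ratner's theorem \cite{Ra}; see \cite[\S3]{Ze}. Now let $\Gamma$
have finite index in $SL(n,\Z)$, where $n=2$ is allowed. If $k<n$ independent
vectors span a subspace with no nonzero rational vector, their orbit is dense in
$V^k$ (\cite{DR}; one passes to finite index by Baire's theorem and ergodicity).
Every proper closed invariant subset of $T^n$ is finite \cite{GS}.

\paragraph{1. Linearization: along hyperplanes.}
We write $O_m$ for a smooth map $u$ on some $B_r^*$ such that
$|D^ku(x)|\le C_k|x|^{m-k}$ for all $k\ge0$. A \emph{chart of order $m\ge2$} is
a local diffeomorphism $\iota:B_R^*\to M$ with two properties. First, it is
injective on the balls $B(x,c|x|)$ for some $c>0$. Second, for each
$\gamma\in\Gamma$ we have, near $0$,
\[
\alpha(\gamma)\circ\iota=\iota\circ f_\gamma,\qquad f_\gamma=\gamma+O_m .
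\]
Both fixed points and sides of walls will provide such charts.

\begin{proposition}\label{local}
Let $\iota$ be a chart of order $m$. Suppose either that
$\Gamma\subset SL(n,\Z)$, or that $\Gamma$ is not integral and $\iota$ has every
order. Then there is a map $\Phi=\iota\circ(\id+O_m)$ on some $B_\rho^*$ such
that
\begin{equation}\label{equiv}
\Phi(\gamma x)=\alpha(\gamma)\Phi(x)\quad\text{whenever } x,\gamma x\in B_\rho^* .
\end{equation}
Its germ is the only continuous solution of the form $\iota(x+O(|x|^2))$.
\end{proposition}

We first construct $\Phi$ on almost every linear hyperplane. This step works for
any lattice.

\begin{lemma}\label{hyper}
For $H$ in an invariant conull set of hyperplanes, there are smooth maps
$\Phi_H:H\setminus0\to M$ with the following properties.

a) $\Phi_{\gamma H}\circ\gamma=\alpha(\gamma)\circ\Phi_H$.

b) $\Phi_H=\iota\circ(\id+O_m)$ near $0$ in $H$. The conull set is an increasing
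union of sets $\mathcal H_K$, on each of which the radius and the constants are
uniform.

c) For almost every pair $(H,H')$, we have $\Phi_H=\Phi_{H'}$ on
$(H\cap H')\setminus0$.
\end{lemma}

\begin{proof}
Compose along a shortest word. By (W), we may then assume that $f_\gamma$ is
defined for $|x|\le c\|\gamma\|^{-\kappa}$, and that each constant in
$f_\gamma-\gamma=O_m$ is polynomial in $\|\gamma\|$.

Put $a=\diag(e^{-1},\dots,e^{-1},e^{n-1})$. Let $\mathcal H_K$ consist of those
$H$ for which there are $g\in G$ with $gH=\{x_n=0\}$, and $\gamma_i\in\Gamma$
with $\gamma_0=1$, such that $h_i=a^ig\gamma_i^{-1}$ satisfies
$\|h_i\|\le K(1+i)^K$. By (W) and the Borel--Cantelli lemma, almost every $H$
lies in some $\mathcal H_K$. We define
\[
\Phi_H(x)=\lim_{i\to\infty}\alpha(\gamma_i)^{-1}\iota(\gamma_ix),\qquad x\in H\setminus0 .
\]
At step $i$, use the coordinate $e^ih_iy$ on the domain of $\iota$. The point
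$\gamma_ix$ then has coordinate $gx$ at every step. Read from step $i+1$ to step
$i$, the map $f_{\gamma_i\gamma_{i+1}^{-1}}$ becomes
\[
F_i=\diag(1,\dots,1,e^{-n})+\epsilon_i,\qquad
|D^k\epsilon_i|\le p_k(i)\,e^{-(m-1)i}|x|^{m-k}
\]
on $B(gx,|gx|/2)$, with $p_k$ polynomial. It is defined there for all large $i$,
and for all $i$ if $x$ is small.

The linear part has norm one and fixes $gH$ pointwise, and the errors are
summable. By the chain rule, the compositions $F_i\circ\dots\circ F_{N-1}$ have
derivatives of each order bounded near $gx$, independently of $N$. On $gH$,
their difference from the identity is bounded, with all derivatives, by a
multiple of the sum of the errors. In particular:

\smallskip
$(*)$ \emph{a small displacement $\delta$ of $gx$ at step $N$ moves the result
in $M$ by $O(\delta)$, uniformly in $N$.}

\smallskip\noindent
Passing from $N$ to $N+1$ causes a displacement $|\epsilon_N(gx)|$. This gives
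convergence and b).

For another choice $(g',\gamma_i')$, the sequence $a^ig'g^{-1}a^{-i}$ is
bounded, so $\|\gamma_i'\gamma_i^{-1}\|$ is polynomially bounded. By $(*)$ the
limit is the same. This proves a). Likewise, $(*)$ shows that a continuous
solution of (\ref{equiv}) of the form $\iota(x+O(|x|^2))$ agrees near $0$ with
every $\Phi_H$. This is the uniqueness in Proposition~\ref{local}.

For c), let $b$ be $a$ with its last two entries exchanged. For almost every $g$
we can write $a^ib^jg=h_{ij}\gamma_{ij}$, with $\|h_{ij}\|$ polynomially bounded
in $N=i+j$. Put $H=g^{-1}\{x_n=0\}$ and $H'=g^{-1}\{x_{n-1}=0\}$, and take
$x\in H\cap H'$. In the coordinates $e^Nh_{ij}y$, a step in either direction has
a linear part of norm one fixing $gx$, so $(*)$ still holds. Thus
$\alpha(\gamma_{ij})^{-1}\iota(\gamma_{ij}x)$ moves by $O(e^{-N/2})$ when one
index changes by one. We pass from $(N,0)$ to $(0,N)$ in $2N$ such moves, and
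the two limits agree.
\end{proof}

By c) and Fubini's theorem, there is a measurable, almost everywhere equivariant
map $\Phi:V\to M$ which equals $\Phi_H$ almost everywhere on almost every $H$.
We shall also fix finitely many hyperplanes, called \emph{markers}, such that
almost every $H$ satisfies c) with all their $\Gamma$-translates. Such an $H$ is
called \emph{compatible}. Almost every hyperplane can serve as a marker.

\paragraph{2. Linearization: from hyperplanes to open sets.}
It remains to prove that $\Phi$ is smooth near $0$. For $SL(n,\Z)$ the
difficulty is that the orbit of a rational vector does not approach $0$. We
therefore stretch segments at a fixed scale. Stretching controls their higher
derivatives, as in the usual bounded distortion argument, and the markers
prevent the value and the first derivative from drifting.

\medskip
\begin{proof}[Proof of Proposition~\ref{local} for $\Gamma\subset SL(n,\Z)$]
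Write $x=(x',x_n)$. Choose $q\ge1$ such that $\Gamma$ contains the maps
$x\mapsto(x'+x_nu,x_n)$ for $u\in q\Z^{n-1}$. Choose a positive definite
symmetric matrix $A_0\in\Gamma\cap SL(n-1,\Z)$, without eigenvalue $1$, whose
largest eigenvalue $\mu$ is simple. Let $v$ be a corresponding unit eigenvector.
Let $Q\subset\R^{n-1}$ be any cube containing a fundamental domain of
$q\Z^{n-1}$.

\smallskip
\emph{Claim.} There is $t_0>0$ such that, on the cone
$\{t(z,1):z\in Q,\ 0<|t|<t_0\}$, we have $\Phi=\iota\circ(\id+\varphi)$ almost
everywhere, and $|\partial_v^k\varphi|\le C_k|t|^{m-k}$ for all $k\ge0$ in the
sense of distributions.

\smallskip
Only finitely many of the maps $x\mapsto(A_0x'+x_nu,x_n)$, $u\in q\Z^{n-1}$,
send a point of $Q\times\{1\}$ into $Q\times\{1\}$. For the norm $|x'|+C|x_n|$
with $C$ large, they all have norm at most $\mu$. Take a closed neighbourhood
$W$ of $v$ in the unit sphere of $\R^{n-1}$ which is preserved and attracted to
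$v$ by $w\mapsto A_0w/|A_0w|$, and on which $\mu/|A_0w|^2\le\vartheta<1$. By
compactness we can choose markers such that, for all $z\in Q$ and $w\in W$, the
line $s\mapsto(z+sw,1)$ meets a marker for some $s\in[-1,-\frac12]$ and for some
$s\in[\frac12,1]$.

Let $\sigma_0(s)=(z_0+sw_0,1)$, $|s|\le1$, be a segment in a compatible
hyperplane $H_0\in\mathcal H_K$, with $z_0\in Q$ and $w_0\in W$. Let
$g_0,g_1,\dots$ be maps from our finite set with $g_j(z_j,1)=(z_{j+1},1)$ and
$z_j\in Q$. Put
\[
r_j=|A_0w_j|^{-1},\quad w_{j+1}=r_jA_0w_j,\quad
\sigma_{j+1}(s)=g_j\sigma_j(r_js),\quad H_{j+1}=g_jH_j .
\]
Fix $t$ and put $\varepsilon=|t|^{m-1}$. We show inductively that
$\Phi_{H_j}(t\sigma_j)=\iota(t(\sigma_j+\xi_j))$, where
\begin{equation}\label{ind}
\|\xi_j''\|_{C^0}\le K_2\varepsilon,\qquad \|\xi_j\|_{C^1}\le K_1\varepsilon .
\end{equation}
We choose first $K_2$, then $K_1$, then $t_0$. For $j=0$ this is
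Lemma~\ref{hyper}~b). By equivariance we can take
\begin{equation}\label{rec}
\xi_{j+1}(s)=g_j\xi_j(r_js)+E_j\bigl((\sigma_j+\xi_j)(r_js)\bigr),
\qquad E_j(y)=t^{-1}(f_{g_j}-g_j)(ty).
\end{equation}
Each derivative of $E_j$ is $O(\varepsilon)$ on the region concerned. Hence
\[
\|\xi_{j+1}''\|_{C^0}\le\vartheta K_2\varepsilon
+C(1+K_1\varepsilon)^2\varepsilon+CK_2\varepsilon^2\le K_2\varepsilon
\]
for $K_2$ large and $t_0$ small. By (\ref{rec}), $\xi_{j+1}$ is small enough for
the local injectivity of $\iota$ to apply. At the two parameters where
$\sigma_{j+1}$ meets a marker, compatibility therefore gives
$|\xi_{j+1}|\le C\varepsilon$, with $C$ depending only on the markers. These
parameters are at least $1$ apart. So
$\|\xi_{j+1}\|_{C^1}\le C'(1+K_2)\varepsilon$, which is (\ref{ind}) for $K_1$
large.

Suppose the derivatives of order less than $k$ are uniformly $O(\varepsilon)$,
where $k\ge3$. Then (\ref{rec}) gives
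\[
\|\xi_{j+1}^{(k)}\|_{C^0}\le
r_j^k(\mu+C\varepsilon)\|\xi_j^{(k)}\|_{C^0}+C_k\varepsilon .
\]
The coefficient is bounded by a constant less than $1$, independent of $k$. Thus
all derivatives of $\xi_j$ are $O(\varepsilon)$ uniformly in $j$, with $t_0$
independent of $k$.

By Fubini's theorem we can fix $w_0$, $K$, and a set $S\subset Q$ of positive
measure, with the following property. For $z_0\in S$ and almost every $t$, the
segment $t\sigma_0$ lies in a compatible $H_0\in\mathcal H_K$, and
$\Phi=\Phi_{H_0}$ almost everywhere on it. The directions $w_j$ do not depend on
$z_0$, and they tend to $v$.

Now $A_0$ is mixing on $\R^{n-1}/q\Z^{n-1}$. So, given any infinite set of times
$j$, almost every $z\in Q$ lies in $A_0^jS$ modulo $q$ for infinitely many of
them. At such a time, $z$ is the centre of one of our segments $\sigma_j$. This
first gives $|\varphi|\le C|t|^m$ almost everywhere. For almost every small $h$,
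it also bounds the $k$-th difference of $\varphi$ with step $hw_j$ at $t(z,1)$
by $C_k|h|^k|t|^{m-k}$. These differences converge to the one with step $hv$ in
$L^1_{\rm loc}$, hence almost everywhere along a subsequence. The Claim follows.

\smallskip
The same argument applies in the coordinates transformed by any
$\gamma\in\Gamma$. Given $x_0\ne0$, Zariski density provides
$\gamma_1,\dots,\gamma_n$ such that $(\gamma_i^{-1}x_0)_n\neq0$ and the vectors
$\gamma_iv$ form a basis. Taking $Q$ large, we get bounds on all
$\partial^k_{\gamma_iv}\varphi$ in a conical neighbourhood of the ray of $x_0$,
near $0$. Rescale to unit size and apply interior regularity to the elliptic
operators $\sum_i\partial_{\gamma_iv}^{2k}$. This gives $\varphi=O_m$ on a
smaller cone. Finitely many such cones cover some $B_\rho^*$, and (\ref{equiv})
holds by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local} for non-integral $\Gamma$]
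By (O) and compactness, there are $\eta>0$ and a Borel map
$s:V\setminus0\to\Gamma$ with finite image such that $|s(x)y|\le|y|/2$ whenever
$\angle(x,y)\le\eta$. Given a small $x$, put $\gamma_0=1$ and
$\gamma_{k+1}=s(\gamma_kx)\gamma_k$. Let
$\Psi_k=f_{\gamma_k}^{-1}\circ\gamma_k$, where $f_{\gamma_k}$ is composed along
this word. Say that $y$ \emph{follows $x$ up to $k$} if
$\angle(\gamma_jx,\gamma_jy)\le\eta$ for $j<k$. Then $|\gamma_jy|\le2^{-j}|y|$
for $j\le k$.

The derivatives of a given order of a composition of $j$ of our maps grow at
most exponentially in $j$, while the maps $f_s-s$ are flat at $0$. So, for $j<k$
and every $N$, each derivative of $\Psi_{j+1}-\Psi_j$ at such a point $y$ is
$O((2^{-j}|y|)^N)$. Thus $\Psi_k(x)$ converges, and each derivative of
$\Psi_k-\id$ at $y$ is $O(|y|^N)$, uniformly in $k$ and $x$.

Choose markers that meet every segment seen from $0$ under an angle at least
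$\eta$. The subspace $\{y:\gamma_ky\to0\}$ is proper, since $\det\gamma_k=1$.
For almost every $x$ we can therefore find a compatible $H\ni x$ which is not
contained in it and satisfies $\Phi(x)=\Phi_H(x)$. For small $\delta>0$ there is
then a first $k$ such that some $y\in H\cap B(x,\delta)$ has
$\angle(\gamma_kx,\gamma_ky)>\eta$. Moreover $k\to\infty$ as $\delta\to0$.

The segment $[x,y]$ follows $x$ up to $k$, and contains a point $z$ with
$\gamma_kz$ on a marker $P$. By Lemma~\ref{hyper} and flatness,
\[
\Phi_H(z)=\alpha(\gamma_k)^{-1}\Phi_P(\gamma_kz)=\iota(\Psi_k(z)+o(1))
=\iota(\Psi_k(x)+o(1)).
\]
Hence $\Phi(x)=\iota(\lim\Psi_k(x))$. So $\Phi=\iota\circ(\id+\varphi)$ almost
everywhere near $0$, with $\varphi(x)=O(|x|^N)$ for every $N$.

Finally, for a suitable $C$ and every small $x$, the ball $B(x,C^{-k}|x|)$
follows $x$ up to $k$. On this ball, the identity
$\Phi=\alpha(\gamma_k)^{-1}\Phi\gamma_k$ shows that $\id+\varphi$ is almost
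everywhere within $O((2^{-k}|x|)^N)$ of $\Psi_k$. Choose $k$ with $C^{-k}|x|$
comparable to $r|h|$. The $r$-th differences of $\varphi$ with step $h$ are then
$O(|h|^r|x|^N)$, for all $r$ and $N$. So $\varphi$ is smooth and flat.
\end{proof}

\paragraph{3. Fixed points and walls.}\mbox{}

\medskip
\begin{proof}[Proof of Theorem~\ref{lin}]
Suppose first that the derivative representation at the fixed point has finite
image. Its kernel $\Gamma'$ is finitely generated, with $H^1(\Gamma',\R)=0$. By
Thurston's stability theorem \cite{Th}, $\Gamma'$ acts trivially near any point
where it fixes the $1$-jet. The set of these points is thus open and closed. So
$\alpha$ has finite image, and is linearized by averaging.

Otherwise the representation is virtually standard. The vanishing of $H^1$ gives
a formal linearization, as in \cite{CG}. By Borel's lemma we obtain coordinates
which define a chart of every order, for a normal subgroup of finite index. By
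uniqueness, the maps given by Proposition~\ref{local} for different $m$ have the
same germ. This germ differs from the chart by a flat map, so it is a smooth
local diffeomorphism at $0$. Its conjugate by any element of $\Gamma$ is another
solution, so it linearizes the whole of $\Gamma$.
\end{proof}

We call \emph{seed} a wall or a point with finite orbit. The proof above shows
that, when $\alpha$ has infinite image, the derivative representation at a point
with finite orbit is virtually standard.

\begin{proposition}\label{wall}
Suppose that $\alpha$ preserves a volume, and let $\Sigma$ be a wall. Each side
of $\Sigma$ virtually has a chart of order $n+1$, in which the density of the
volume tends to a positive constant at $0$. If $\Gamma$ is integral,
Theorem~\ref{class}~ii) holds near $\Sigma$.
\end{proposition}

\begin{proof}
Pull back a tubular neighbourhood to $S^{n-1}\times(-1,1)$, with deck
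transformation $(\theta,t)\mapsto(-\theta,\pm t)$ if $\Sigma=\R P^{n-1}$.
Normalize $t$ so that the volume is $d\theta\,dt$ along $t=0$. The action
virtually lifts to germs $f_\gamma$ which preserve the sides and are projective
on $t=0$.

Say that $f$ agrees with $L$ \emph{to order $j$} if their $\theta$-components
differ by $O(t^j)$ and their $t$-components by $O(t^{j+1})$. The Jacobian of
$\theta\mapsto\gamma\theta/|\gamma\theta|$ is $|\gamma\theta|^{-n}$, so
invariance of the volume gives order $1$. If there is agreement to order $j$,
put $m=1+nj$. In the coordinate $x=|t|^{1/n}\theta$ we then have
\[
f_\gamma(x)=\gamma x+(\mathrm{sign}\,t)^jc_\gamma(x)+O_{m+n},
\]
with $c_\gamma$ homogeneous of degree $m$. This proves the first assertion.

Let $\Gamma$ be integral. Proposition~\ref{local} gives linearizations
$\id+\varphi^\pm$ on the two sides. Let $\psi$ be a $C^\infty_{\rm loc}$ limit
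point of $\lambda^{-m}\varphi^+(\lambda x)$ as $\lambda\to0$. Then
\[
\psi(\gamma x)-\gamma\psi(x)=c_\gamma(x),\qquad|\psi(x)|\le C|x|^m .
\]
The difference $\omega$ of two continuous solutions is equivariant. Suppose $x$
lies on the most contracted eigenline of some $\gamma$ with $\gamma^{-1}$
proximal. Then $\omega(x)=\gamma^{-k}\omega(\gamma^kx)\to0$, since $m>1$. Such
lines are dense, so $\psi$ is unique, and hence homogeneous of degree $m$.

The change of coordinates
$x\mapsto x+(\mathrm{sign}\,t)^j\psi(x)=|t|^{1/n}(\theta+t^j\psi(\theta))$ is a
smooth diffeomorphism in $(\theta,t)$ across $t=0$. It raises the order of
agreement to $j+1$. By uniqueness, it does not change the two linearizations as
maps to $M$. In coordinates of order $j$, they differ from the identity by a map
whose $k$-th derivatives in $(\theta,t)$ are $O(|t|^{j-k})$. So they glue to a
$C^{j-1}$ map, for every $j$. The glued map is thus a smooth local
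diffeomorphism. By uniqueness, it commutes with the deck transformation.
\end{proof}

\paragraph{4. Siegel domains.}
Let $\Gamma\subset SL(n,\Z)$. Let $\Phi$ be the linearization given above, at a
fixed point with standard derivative or on one side of a wall. By (\ref{equiv}),
it extends to an equivariant local diffeomorphism on the dense open set
$\Omega=\Gamma B_\rho^*$. The set $\Phi(\Omega)$ is disjoint from the seed, and
$\Phi(x)$ tends to the seed as $x\to0$. The idea of the next proof, which is to
study the pairs of points identified by $\Phi$, is Zeghib's \cite[\S3]{Ze}.

\begin{proposition}\label{siegel}
If a finite invariant measure gives positive mass to $\Phi(\Omega)$, then
$\Phi(\Omega)$ is a torus piece, and $\Phi$ is affine for its flat structure.
\end{proposition}

\begin{proof}
The set $\mathcal R=\{(x,y)\in\Omega^2:\Phi(x)=\Phi(y)\}$ is an invariant closed
submanifold of $\Omega^2$ of dimension $n$. No orbit in it is dense in $V^2$.
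Take $(x,y)\in\mathcal R$, where $x$ has rationally independent coordinates. By
(O), $y=\lambda x+b$, with $b$ on a rational line.

The orbit of $x$ under the stabilizer of $b$ is dense in $V$. For $b=0$ this is
(O). Otherwise we may assume that $b$ lies on the first axis. The unipotent
elements of the stabilizer then translate $x_1$ by a dense subgroup of $\R$, and
(O) in dimension $n-1$ applies to the other coordinates. Consequently the map
$g:x'\mapsto\lambda x'+b$ satisfies $\Phi\circ g=\Phi$ on
$\Omega\cap g^{-1}\Omega$. We have $\lambda\neq0$, since $\Phi$ is not constant.

Let $D$ be the group of all invertible maps of this form, with $b\in V$
arbitrary, which preserve $\Phi$. It is normalized by $\Gamma$. Its translation
subgroup $\Lambda$ is discrete, since $\Phi$ is locally injective. By
irreducibility, $\Lambda$ is zero or a lattice.

No element $g\in D$ has $|\lambda|<1$. Indeed, if $b=0$, the relation
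$\Phi(\lambda^kx)=\Phi(x)$ contradicts the convergence to the seed. If $b\neq0$,
a commutator of $g$ with some element of $\Gamma$ is a nonzero translation, and
its conjugates by powers of $g$ contradict discreteness. So $\lambda=\pm1$
throughout, and $D$ acts properly.

The map $\Phi$ extends to $D\Omega$ as a local diffeomorphism, and almost all of
its fibres are $D$-orbits. By properness, so are all of them. Hence
$\Phi(\Omega)\simeq D\Omega/D$. If $\Lambda=0$, then $D\subset\{\pm1\}$, and the
finite measure would project to an invariant measure on $\PP(V)$, which is
impossible. So $\Lambda$ is a lattice. By (O), the complement of
$D\Omega/\Lambda$ in $V/\Lambda$ is finite. If $D\neq\Lambda$, the centre of a
point reflection in $D$ has finite orbit in $V/\Lambda$, and we take it as the
origin.
\end{proof}

\begin{lemma}\label{overlap}
Two torus pieces that meet have the same flat structure on their intersection.
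Each piece lies in a unique maximal one, and distinct maximal pieces are
disjoint. If $M$ is closed, there are at most $b_2(M)$ maximal pieces.
\end{lemma}

\begin{proof}
Let $U$ and $U'$ be pieces that meet. By (O), $U\cap U'$ is cofinite in both. At
the points with finite orbit, which are dense, the derivative of the transition
map virtually intertwines the two linear representations. By Schur's lemma it is
everywhere a multiple of one fixed isomorphism, so the transition map is affine.
A point of $U'\setminus U$ therefore fills a puncture of $U$, and the conjugacy
extends across it. Filling all such punctures gives a piece that contains every
piece meeting $U$.

A nonzero constant $2$-form on $T^n$ is invariant under $-1$. After adding an
invariant exact form, it vanishes near the punctures. It then extends by zero to
a closed form on $M$, with nonzero integral over some $2$-torus mapped into the
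piece. Disjoint pieces give independent classes in $H^2(M;\R)$.
\end{proof}

\paragraph{5. Finding a seed.}
From now on $M$ is closed. Let $\nu$ be an ergodic invariant probability. By
cocycle superrigidity \cite{FMa}, the derivative cocycle over $\nu$ is
measurably cohomologous either to a cocycle with values in a compact group or,
up to sign and an automorphism of $G$, to the standard representation. In the
second case we call $\nu$ \emph{hyperbolic}.

Let $\widehat M=(M^2\setminus\text{diagonal})\sqcup\PP(TM)$ be the blow-up of
the diagonal. It is a compact $\Gamma$-space. Fix a finite symmetric generating
set and the associated random walk. The mean over the generators $s$ of
\[
\log\frac{d(\alpha(s)y,\alpha(s)y')}{d(y,y')}
\]
extends to a continuous function $\beta$ on $\widehat M$. If $\nu$ is
hyperbolic, we push measures forward to $\PP(V)$ by the measurable
trivialization, and obtain from \cite{Fu} the following two facts.

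\smallskip
(H1) No invariant probability on $\PP(TM)$ projects to $\nu$.

(H2) Every stationary probability on $\PP(TM)$ that projects to $\nu$ gives
$\beta$ a positive integral, equal to the top exponent of the walk.

\begin{lemma}\label{pos}
If $\nu$ is hyperbolic and non-atomic, some element of $\Gamma$ has positive
entropy.
\end{lemma}

\begin{proof}
Almost every ergodic component $\eta$ of $\nu\times\nu$ has marginals $\nu$ and
gives no mass to the diagonal. The function $u=-\log d(y,y')$ changes by at most
a constant $C$ under each generator. By property (T), there is $\kappa>0$,
independent of $\eta$, such that the generators enlarge any set of measure at
most $1/2$ by a factor $1+\kappa$. If $\tau$ is a median of $u$, it follows that
$\eta(u>\tau+jC)\le(1+\kappa)^{-j}$.

These medians are bounded above. Otherwise a limit of components on $\widehat M$
would give positive mass to $\PP(TM)$. Its restriction to $\PP(TM)$ would
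project to a multiple of $\nu$, contrary to (H1). Hence
$(\nu\times\nu)(d<r)=O(r^\delta)$ for some $\delta>0$, and $\nu$ has positive
lower pointwise dimension almost everywhere.

Take $\gamma\in\Gamma$ with no eigenvalue of modulus one. Then $\alpha(\gamma)$
has no zero exponent for $\nu$. A measure with no zero exponent and with zero
entropy has pointwise dimension zero (\cite{LY}; see \cite{BPS} for non-ergodic
measures).
\end{proof}

\begin{proposition}\label{finite}
If some element has positive entropy for $\nu$, then $\Gamma$ is integral, $\nu$
is absolutely continuous, and its support contains a finite orbit.
\end{proposition}

\begin{proof}
By Ruelle's inequality, $\nu$ is hyperbolic. Brown and Lee
\cite[Corollary 1.1, Theorem 1.4]{BL} prove that $\Gamma$ is integral. They also
prove that, after passing to a finite index subgroup and to an ergodic
component, the action is measurably isomorphic to an affine action on $T^n$ or
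$T^n/\pm1$. By (R), this affine action is virtually linear. So we may assume
that $\Gamma\subset SL(n,\Z)$, and that there is a measurable equivariant map
$\Theta:T^n\to M$, at most two-to-one, which sends Haar measure to $\nu$.

Let $Z\subset T^n\times M$ be the support of the measure carried by the graph of
$\Theta$. It is compact and invariant, and its fibres $Z_x$ are nonempty subsets
of the support of $\nu$.

\smallskip
\emph{Step 1. For almost every $x$, the fibre $Z_x$ is a point.}
Choose a totally irreducible subgroup $\Delta\simeq\Z^{n-1}$ of $\Gamma$,
diagonalizable over $\R$. Its exponents for $\nu$ are in general position, and
it has positive entropy. By Katok and Rodriguez Hertz
\cite[Theorems 1 and 2]{KR2}, $\nu$ is then absolutely continuous, and there is
a measurable isomorphism $h$ of this $\Delta$-action with an affine Cartan
action on $T^n$ or $T^n/\pm1$. Moreover $h$ is a diffeomorphism along almost
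every stable manifold, and extends continuously to an open set $O\subset M$ of
full measure.

We compare $h$ with $\Theta$. The map $h\circ\Theta$ defines a virtually
$\Delta$-invariant measure on $T^n\times T^n$, with Haar marginals and finite
fibres over both factors. By \cite[Theorem 1.1]{EL}, it is a finite sum of
measures, each invariant under a closed subgroup modulo which it has zero
entropy. Each of these subgroups projects onto both factors, because the factors
are irreducible and have positive entropy. Since the fibres are finite, the
measure is a finite sum of Haar measures on cosets of $n$-dimensional subtori.
So, near almost every point, $h\circ\Theta$ agrees almost everywhere with an
invertible affine map. Locally we may assume that this map is the identity.

We now use boxes, as in \cite{KR2}. Take coordinates along the eigenvectors of
$\Delta$. The coordinate hyperplanes are stable leaves. On almost every one of
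them, $\Theta$ therefore has a $C^1$ version, and this version satisfies
$h\circ\Theta=\id$ wherever it takes values in $O$. These versions agree on
almost every intersection of two hyperplanes. Their derivatives along the $n$
axes are independent, since they span the Oseledets lines.

By Lusin's theorem and the density theorem, for almost every $x$ there are boxes
$B\ni x$ of arbitrarily small size $\delta$ with the following properties. Their
faces lie in such hyperplanes, at distance between $\delta$ and $2\delta$ from
$x$. In a chart of $M$, the map $\Theta|_{\partial B}$ is $o(\delta)$-close to a
fixed invertible affine map sending $x$ to $\Theta(x)$. Thus
$\Theta(\partial B)$ separates $\Theta(x)$ from the complement of a ball of
radius $O(\delta)$ contained in $O$.

Almost every $y$ in the interior of $B$ is joined to $x$, within this interior,
by two segments lying in coordinate hyperplanes through $x$ and $y$. The map
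$\Theta$ is continuous on this path. The image of the path avoids
$\Theta(\partial B)$, because $h\circ\Theta=\id$. So $\Theta(y)$ lies in the
ball, and $Z_x=\{\Theta(x)\}$.

\smallskip
\emph{Step 2. Some rational fibre is a point.}
For large primes $p$, the group $\Gamma$ maps onto $SL(n,\Z/p)$, and so is
transitive on the set $X_p$ of points of order $p$ in $T^n$. Suppose that, for
infinitely many $p$, some fibre $Z_x$ with $x\in X_p$ contains two distinct
points $y,y'$. Start the random walk at $(x,y,y')\in T^n\times\widehat M$, and
let $\eta_p$ be a limit of the Ces\`aro averages of its laws. This measure is
stationary and projects to the uniform measure on $X_p$. The integral
$\int\beta\,d\eta_p$ is a limit of the expectations of
$N^{-1}\log(d(y_N,y_N')/d(y,y'))$. It is at most $0$, since $M$ has finite
diameter.

Let $\eta$ be a limit of the $\eta_p$. It projects to Haar measure on $T^n$, and
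on its support both points of $M$ lie in the fibre of $Z$. By Step 1, its image
in $\widehat M$ is carried by $\PP(TM)$ and projects to $\nu$. But
$\int\beta\,d\eta\le0$, which contradicts (H2). So for large $p$ the fibres over
$X_p$ are points, and they form a finite orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{entropy}]
Linearize at a point with finite orbit in the support of $\nu$. Since $\nu$ has
no atom, Proposition~\ref{siegel} gives a torus piece of positive measure. By
ergodicity, its finitely many translates carry $\nu$. On each of them $\nu$ is
absolutely continuous and virtually invariant, hence a multiple of Haar measure.
\end{proof}

Let $A$ be the positive diagonal subgroup of $G$. For a compact invariant set
$E\subset M$, the suspension $(G\times E)/\Gamma$ is a $G$-space fibred over
$G/\Gamma$.

\begin{proposition}\label{seed}
Suppose that $\alpha$ preserves a volume. If the suspension of $E$ carries an
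$A$-invariant probability which projects to Haar measure and has a nonzero
fibrewise Lyapunov exponent, then $E$ contains a seed.
\end{proposition}

\begin{proof}
We may take the measure ergodic. By \cite[Proposition 5.1]{BRW2}, it is
invariant under each root group $U_{ij}$ whose root is not a positive multiple
of a fibrewise exponent. So at most $n$ root groups fail to preserve it.

The relation ``$i=j$, or $U_{ij}$ preserves the measure'' is transitive. Suppose
that $i$ and $j$ are incomparable. The relation then misses $(i,j)$ and $(j,i)$.
For each other $k$, it also misses one of $(i,k),(k,j)$ and one of
$(j,k),(k,i)$. This makes $2n-2>n$ pairs, which is impossible. So the relation
is a total preorder, and the measure is invariant under the identity component
of a Borel subgroup $P\supset A$. After a finite average, it is $P$-invariant
and ergodic.

If it is not $G$-invariant, it is carried by the suspension of finitely many
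walls, by \cite[Theorem 1.5]{BRW3}. One of them meets $E$, and lies in $E$
because the projective action is minimal. If it is $G$-invariant, it comes from
a hyperbolic measure on $E$. Either this measure is a finite orbit, or
Lemma~\ref{pos} and Proposition~\ref{finite} apply.
\end{proof}

\paragraph{6. First application: volume-preserving actions.}\mbox{}

\medskip
\begin{proof}[Proof of Theorem~\ref{class}]
Fix a Riemannian metric that induces the invariant volume.

\smallskip
\emph{Step 1. There is a seed.}
We use Brown, Fisher and Hurtado \cite[\S1 and Theorem D]{BFH}. Either $\alpha$
preserves a Riemannian metric, or the suspension of $M$ carries a measure as in
Proposition~\ref{seed}. In the first case, superrigidity shows that the isometry
group contains a compact form of $G$, because the image is infinite. This is
impossible, since $n^2-1>n(n+1)/2$.

\smallskip
\emph{Step 2. The lattice is integral.}
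Suppose not. By Proposition~\ref{finite} and Pesin's entropy formula, almost no
ergodic component of the volume is hyperbolic. So there is an invariant
measurable metric, and hence an invariant measure on $\PP(T^*M)$ that projects
to the volume.

Pass to a finite index subgroup and pull this measure back by a chart at the
seed. Dilate, normalize, and take a limit. We obtain an invariant Radon measure
on $(V\setminus0)\times\PP(V^*)$ that projects to Lebesgue measure. Let $m_x$ be
its conditional probabilities, and let $e_1$ be the first basis vector. Then
$\int_{\Gamma\backslash G}g^{-1}m_{ge_1}\,dg$ is a probability on $\PP(V^*)$
invariant under the stabilizer of $e_1$ in $G$. The unipotent radical of the
stabilizer forces it to lie on $\PP(e_1^\perp)$. There $SL(n-1,\R)$ preserves no
probability, a contradiction.

By Theorem~\ref{lin} and Propositions~\ref{wall} and~\ref{siegel}, each point
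with finite orbit now lies in a torus piece. Each side of a wall is a
neighbourhood of a puncture of a torus piece. In particular, pieces exist.

\smallskip
\emph{Step 3. Every puncture accumulates on a seed.}
Let $U$ be a maximal piece. Parametrize a neighbourhood of one of its punctures
by an affine map $\Phi:B_{r_0}^*\to U$, with $r_0$ small. Replace $\Gamma$ by a
finite index subgroup that fixes the puncture. The set $E$ of limit values of
$\Phi(x)$ as $x\to0$ is compact, invariant, and disjoint from $U$. Suppose that
it contains no seed.

We first find arbitrarily small $x$ such that
\begin{equation}\label{near}
d(\Phi(x),E)\le C|x| .
\end{equation}
Take $y=\Phi(x_1)$ with $x_1$ very small, and let $\delta=d(y,M\setminus U)$.
The ball $B(y,\delta)$ lies in $U$ and avoids $\Phi(\{|x|=r_0/2\})$. So it lies
in $\Phi(B_{r_0/2}^*)$, and its closure meets $E$. Its volume is at least
$c\delta^n$. On $U$, the volume is a multiple of Haar measure, by ergodicity.
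The ball therefore contains a point $\Phi(x)$ with $|x|\ge c'\delta$. This point
satisfies (\ref{near}), and $x\to0$ as $x_1\to0$.

Choose a fundamental domain for $G/\Gamma$ made of elements of minimal norm.
Take $a$ as in \S1. For $g$ in the domain, write $a^Tg=h_T\gamma_T(g)$, with
$h_T$ in the domain. By (W) and subadditivity, the limit
\[
\chi=\lim_{T\to\infty}\frac1T\int\log\max_{p\in E}\|D_p\alpha(\gamma_T(g))\|\,dg
\]
exists and is nonnegative. Suppose that $\chi>0$. Average along the $a$-orbits
of points where the maximum is attained, and then along $A$. All these measures
project to Haar measure, so no mass escapes and the top exponent is upper
semicontinuous. We obtain a measure as in Proposition~\ref{seed}, contrary to
our assumption. Hence $\chi=0$.

Fix $T_0$ such that $\psi(g)=\log(2\max_E\|D\alpha(\gamma_{T_0}(g))\|)$ has mean
less than $T_0/10$. For almost every $g$, the Birkhoff and Borel--Cantelli
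theorems give
\[
\sum_{l<j}\psi(h_{lT_0})\le jT_0/10+C(g),
\]
and $\|h_{jT_0}\|$ is polynomially bounded in $j$. By (W), the increment
$s_j=\gamma_{(j+1)T_0}\gamma_{jT_0}^{-1}$ is a word of length $O(\log(j+2))$. So
$\alpha(s_j)$ and its subwords have polynomially bounded $C^2$ norms. In
particular $\|D\alpha(s_j)\|\le\exp\psi(h_{jT_0})$ within an inverse polynomial
distance of $E$.

Fix $n$ such elements $g$ whose last rows are linearly independent. Given $x$ as
in (\ref{near}), one of them satisfies $|(gx)_n|\ge c|x|$. Let $T$ be the first
multiple of $T_0$ beyond $\log(1/|x|)$. Follow the path from $1$ to
$\gamma_T(g)$ obtained by spelling out the $s_j$. By induction on $j$, every
$\gamma$ on this path satisfies
\[
d(\alpha(\gamma)\Phi(x),E)\le C|x|^{9/10}\,T^{C},
\]
which tends to $0$ with $x$. On the other hand,
$|\gamma_Tx|\ge c\,e^{(n-1)T}|x|\,T^{-C}\to\infty$. Fix $r_1$ such that the
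generators map $B_{r_1}^*$ into $B_{r_0/2}^*$. At the first $\gamma$ on the path
with $|\gamma x|\ge r_1$, the point $\alpha(\gamma)\Phi(x)=\Phi(\gamma x)$ lies
in a fixed compact subset of $U$. This is a contradiction.

\smallskip
\emph{Step 4. Assembly.}
Let $S\subset E$ be a seed. If $S$ were a point, the piece containing it would
meet $U$. Then $S\in U$ by Lemma~\ref{overlap}, which is false. So $S$ is a
wall, and $\Phi(x)$ accumulates on it from one side. This side is a
neighbourhood of a puncture of a piece that meets $U$, and is thus contained in
$U$. That puncture must be the given one. Hence $E=S$, and
$x=|t|^{1/n}\theta$ is an affine coordinate there, by Lemma~\ref{overlap}.

There are finitely many maximal pieces, hence finitely many punctures and walls.
Distinct walls are disjoint by minimality, and they avoid the pieces by (O). The
union of the walls and the maximal pieces is open, by Proposition~\ref{wall}. It
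is closed by what we have just proved, so it is $M$. Finally, $\Gamma$ permutes
the walls and the maximal pieces, and it preserves the flat structure by
Lemma~\ref{overlap}.
\end{proof}

The flat charts and the charts $(\theta,t)$ form an invariant analytic atlas. So
these $C^\infty$ actions turn out to be analytic, and they appear in the list of
\cite{RW}. Walls as the source of blow-ups come from \cite{BRW3}, and our final
assembly is parallel to the one in \cite{RW}.

The volume is used to find the walls, to fix the transverse derivative along
them, and to prove (\ref{near}). Without it, that derivative can be neutral, as
in the tubes of \cite{FMe}, and Proposition~\ref{local} no longer applies. This
is where our method stops short of the full $C^\infty$ conjecture.

\paragraph{7. Second application: actions on the torus.}\mbox{}

\medskip
\begin{proof}[Proof of Theorem~\ref{torus}]
i) An embedded $S^{n-1}$ or $\R P^{n-1}$ in $T^n$ has finite fundamental group,
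so it lifts to $\R^n$. By a theorem of Hopf, $\R P^{n-1}$ does not embed in
$\R^n$. So all walls are spheres, and no piece is a quotient by $\pm1$.

A lifted wall would bound a bounded domain. This domain would contain a
component of the preimage of a piece. That component has finite volume, so it is
a finite cover of a punctured torus. It therefore contains a closed hypersurface
which some loop crosses exactly once. This is impossible in $\R^n$. Hence there
are no walls, $M$ is a single piece without punctures, and $\Gamma$ preserves
its flat structure.

ii) Since $\Gamma$ is finitely presented, both the action on $\pi_1(T^n)$ and
the property of lifting to an action on $\R^n$ are locally constant for the
$C^0$ topology. Consider the actions which lift, and whose action on $\pi_1$ is
conjugate in $GL(n,\Z)$ to the standard one. They form an open and closed set.
By i), a volume-preserving action in this set is conjugate to an affine one. Its
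lift has a fixed point, because $H^1(\Gamma,\R^n)=0$. So it is conjugate to the
linear action.
\end{proof}

Earlier global results on the torus assume an Anosov element \cite{KLZ,BRW1}, a
dominated splitting \cite{Le}, or analyticity \cite{Ze,KR1,RW}. Openness for the
$C^0$ topology was left open in \cite[\S5]{Ze}, and part ii) gives it for
volume-preserving actions.

The volume in part i) cannot be replaced by an arbitrary non-atomic measure.
Fisher and Melnick \cite{FMe} blow up a fixed point of the linear action and
insert an invariant disc, which gives non-affine actions on $T^n$. If $\Gamma$
has a second fixed point, that point stays in the support of an invariant
non-atomic measure. So \cite[Theorem 1 iii)]{Ze} needs an additional hypothesis.
What remains true under its hypotheses, in class $C^\infty$, is that the fixed
point lies in a torus piece. This follows from Theorem~\ref{lin} and
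Proposition~\ref{siegel}.

\end{document}
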